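\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\renewcommand{\O}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\res}{res}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\frakp}{\mathfrak{p}}
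\newcommand{\frakH}{\mathfrak{H}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\dbar}{\overline{\partial}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\title[Non-critical $L$-values and regulators of rank two]{Non-critical $L$-values for Hilbert-Siegel modular forms and Beilinson regulators of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\pi$ be generated by a Hilbert-Siegel cusp form of general type, of any degree and any cohomological weight.
Let $\mu$ be a quadratic Hecke character such that the standard $L$-function $L(s,\pi,\mu)$ has a double zero at $s=0$.
We construct two extensions of motives and prove Beilinson's regulator formula for $L''(0,\pi,\mu)$, up to an algebraic factor and with the Petersson norm as the period.
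As a consequence, we obtain such a formula for every even symmetric power of a non-CM elliptic curve over a real quadratic field.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem in number theory is to describe the leading terms of automorphic $L$-functions at integers.
For the standard $L$-functions of Siegel modular forms, the critical values are studied by Harris \cite{Har}, Sturm \cite{Stu}, Shimura \cite{Shi}, Liu \cite{Liu} and many others.
Horinaga and Kakuhama \cite{HK} treat the critical points in the left half plane over totally real fields.
In all these results, the transcendental part of the $L$-value is a Petersson norm times a power of $\bpi=3.14\ldots$.

However, a point is critical only if the twisting character has the right sign at every real place.
If the sign is wrong at $r$ places, the $L$-function vanishes to order $r$ at $s=0$, and Beilinson \cite{Bei} predicts an additional factor, the determinant of an $r\times r$ matrix of regulators.
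The known approach to this prediction for non-abelian motives pushes forward a Siegel unit or an Eisenstein class (see \cite{Bei,Kin,Lem}).
It produces one class and one integral, and so it applies to motives which split into pieces with $r\le1$.
For $r=2$, A'Campo, Bekki and Horawa \cite{ABH} construct pairs of classes on squares of curves of genus two.
They verify the formula numerically and prove it for some modular curves.
The obstruction in general is that no integral representation of the $L$-function has the shape of a determinant.

The present paper treats the case $r=2$ in every degree.
Roughly speaking, we obtain the determinant from Poincar\'e duality on a manifold which is not algebraic.
We transfer a cusp form of degree $n$ to two spaces.
The first is a Shimura variety $X$ for $\O(2n,2)$, which carries the motive.
The second is a quotient $Y$ of a product of two real hyperbolic spaces of dimension $2n+1$.
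The corresponding part of $H^{2n+1}(Y)$ has dimension two, so the cup product computes the determinant of its period matrix.
We identify this matrix with a regulator matrix on $X$, and obtain the following result.

\begin{thm}[Corollary \ref{cor_main} and Proposition \ref{prop_motive}]\label{thm_intro}
Let $F$ be a totally real field and let $n\ge1$.
Let $\pi$ be a cuspidal automorphic representation of $\Sp_{2n}(\A_F)$ whose transfer to $\GL_{2n+1}$ is cuspidal.
Suppose that $\pi_u$ is a holomorphic discrete series representation of weight $(\lambda_{u,1},\dots,\lambda_{u,n})$ at every real place $u$.
Let $\mu$ be a Hecke character with $\mu^2=\mathbf 1$ such that $\mu_u=\sgn^n$ for exactly two real places $u=v,w$.
Then there are a motive $M$ over $F$ of rank $2n+1$ with $L^S(s,M)=L^S(s,\pi,\mu)$ for a finite set $S$, and two extensions of geometric origin over $F$,
\[
0\to M(1)\to\calE_j\to\mathbf 1\to0\qquad(j=1,2),
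\]
such that
\[
L''(0,\pi,\mu)\in\Qbar^\times\cdot\bpi^{\sum_{u}\sum_{i}\lambda_{u,i}}\,\langle\varphi,\varphi\rangle\,
\det\begin{pmatrix}r_v(\calE_1)&r_v(\calE_2)\\ r_w(\calE_1)&r_w(\calE_2)\end{pmatrix}.
\]
Here $r_v,r_w$ are the Beilinson regulators, and $\varphi\in\pi$ is a nonzero holomorphic cusp form with Fourier coefficients in a CM field.
The Petersson norm is taken for the Tamagawa measure.
\end{thm}

The theorem is the formula of \cite{HK} at $s=0$ with the regulator inserted.
As in \cite{HK}, the Petersson norm takes the place of Deligne's period.
We work with motives through their realizations.
The $\calE_j$ are explicit subquotients of the cohomology of a square of four projective Shimura varieties.
We do not prove that they are integral; see Remark \ref{rem_final} for the precise relation to Beilinson's conjecture.
We use Arthur's classification \cite{Art,CZ}, with its usual dependence on the twisted weighted fundamental lemma.

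The theorem applies to symmetric powers.

\begin{cor}\label{cor_intro}
Let $A$ be a non-CM elliptic curve over a real quadratic field, and let $n\ge1$.
Let $\mu^2=\mathbf 1$, with $\mu_u=\sgn^n$ at both real places; for example, $\mu=\mathbf 1$ if $n$ is even.
Then the formula of Theorem \ref{thm_intro} holds for $L''(n,\Sym^{2n}A\otimes\mu)$, with $\varphi$ the form of degree $n$ and weight $n+1$ attached to $\Sym^{2n}A$.
\end{cor}

Our strategy is to lift harmonic forms on both $X$ and $Y$ to $\Sp_{2n+2}$.
The two lifts give the same non-holomorphic cusp forms $f$, up to scalars which the Rallis inner product formula determines.
The main idea is to attach Fourier coefficients to $f$ and to compute them twice.
We take two holomorphic theta series $G_1,G_2$, solve $\dbar\Psi_i=G_if$, and consider the holomorphic form
\[
G_2\Psi_1-G_1\Psi_2\mod (G_1,G_2).
\]
Multiplication by $G_i$ corresponds to an embedding of $X$ or $Y$ into a larger locally symmetric space.
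On the side of $Y$, the coefficients are intersection numbers.
On the side of $X$, they are regulators.

The theta forms are those of Kudla and Millson \cite{KM} and Funke and Millson \cite{FM}.
Their integrals over chains with boundary are studied in \cite{FK}, and logarithms of algebraic numbers appear as coefficients of mock modular forms of weight one in \cite{DL}.
Our comparison is guided by the conjectures of Prasanna and Venkatesh \cite{PV}, Horawa \cite{Hor} and Oh \cite{Oh}.
They predict that regulators govern the rational structures on Betti and coherent cohomology, and they use duality to test this against $L$-values.

\section{Preliminaries}

\subsection{Basic notation and assumptions}

Let $\Qbar\subset\C$ and $\E=\Qbar\cap\R$.
We write $a\sim b$ if $a\in\Qbar^\times b$.
Let $\A$ be the adele ring of $F$, let $\A_\fin$ be its finite part, and put $[H]=H(F)\backslash H(\A)$.
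Weil representations $\omega$ are taken for the standard additive character.
We use Howe duality \cite{How,GT} and the conservation relations \cite{SZ} freely.

Let $\pi$ and $\mu$ be as in Theorem \ref{thm_intro}, and let $\Pi$ be the transfer of $\pi$.
The letter $x$ always denotes one of the places $v,w$.
Put
\[
g=n+1,\qquad k_u=(\lambda_{u,1}-g,\dots,\lambda_{u,n}-g).
\]
Then $k_u$ is a partition, whose size we denote by $|k_u|$.
The parameter of $\Pi_u$ is $\delta_u\oplus\sgn^n$, where $\delta_u=\bigoplus_i\Ind_{\C^\times}^{W_\R}(z/\bar z)^{\lambda_{u,i}-i}$.
By $L(s,\pi,\mu)$ we mean the finite part of $L(s,\Pi\otimes\mu)$.
Its factor at $u$ is
\begin{equation}\label{eq_gamma}
\Gamma_\R(s+\epsilon_u)\prod_{i=1}^n\Gamma_\C(s+\lambda_{u,i}-i),
\end{equation}
where $\epsilon_u=0$ if $\mu_u=\sgn^n$ and $\epsilon_u=1$ otherwise.
Since $L(1,\pi,\mu)\neq0$, the zero at $s=0$ has order two.

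Fix a finite place $p_0$ at which $\Pi$ and $\mu$ are unramified.
Fix a quadratic Hecke character $\kappa$, ramified at $p_0$, with $\kappa_u=\sgn^{n+1}$ for all real $u$.
The points $0$ and $1$ are critical for $L(s,\pi,\kappa)$.
Put $\chi=\mu\kappa$.
It is odd exactly at $v$ and $w$.

\subsection{Locally symmetric spaces and measures}

Let $U$ be a quadratic space over $F$ of even dimension at least $2g$, with signature $(p_u,q_u)$ at $u$.
We say that $U$ has \emph{type I} if $q_u=2$ at one place, and \emph{type II} if $q_v=q_w=1$.
In both cases we require $q_u=0$ at the other places.
Put
\[
X_U=\O(U)(F)\backslash\O(U)(\A)/K_UK,\qquad K_U=\prod_u\O(p_u)\times\SO(q_u).
\]
The neat level $K$ is always taken small enough and is omitted.
If $U$ has type II, then $\O(U)(F)$ acts on the orientation by $\det_v\det_w=1$, so $X_U$ is oriented.

On $\O(U_u)$ we use the product of the probability measure on $\O(p_u)\times\O(q_u)$ and the Riemannian measure given by the trace form.
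On $\O(U)(\A_\fin)$ we use a measure for which open compact subgroups have rational volume.
Integrals over $X_U$ are multiplied by the volume of $K$.

Consider the ring of polynomials in $(y_1,\dots,y_n)\in U_u^n$, modulo the inner products $(y_i,y_j)$.
Its $\GL_n$-highest weight vectors of weight $k_u$ form the irreducible representation $[k_u]$ of $\O(U_u)$.
Let $E$ be the local system $\bigotimes_u[k_u]$ on $X_U$.
It is defined over $\E$ and carries a symmetric pairing.

Let $U_0$ be totally positive definite.
For an $E$-valued form $\alpha$ on $X_{U\oplus U_0}$, put
\[
(\res\alpha)(h)=\int_{[\O(U_0)]}\alpha(hh_0)|_U\,dh_0,\qquad h\in\O(U)(\A).
\]
Here $dh_0$ is the probability measure, and $|_U$ restricts both the form and the polynomial.
Thus $\res$ is a rational linear combination of pullbacks along finitely many maps $X_U\to X_{U\oplus U_0}$.

\subsection{Motives and regulators}\label{subsec_motives}

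Let $U$ have type I.
For each real place $u$, there is a unique space $U^u$ of type I which is indefinite at $u$ and has the same finite part as $U$.
The $X_{U^u}$ are the complex fibers of a single smooth projective variety over $F$ (cf.\ \cite{BY}).
By \cite{Mil}, it parametrizes abelian motives of K3 type with an action of $F$, a quadratic form and a level structure, where $F$ acts on the line of type $(1,-1)$ through the base field.
This description does not refer to $u$.
It shows that $E$, the maps occurring in $\res$, and the special cycles of \S\ref{subsec_theta} are defined over $F$, and are given by the same formulas at every $u$.

A motive will mean a system of realizations over $F$ with coefficients in $\E$.
It is \emph{of geometric origin} if it is a Tate twist of a subquotient of the cohomology of a finite complex of smooth projective varieties over $F$, with coefficients in families of abelian motives.
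If all $\lambda_{u,i}$ equal $n+1$, only constant coefficients occur below.

Let $M$ be polarized of weight $0$ with $\dim M_x^{0,0}=1$.
Choose a real generator $m_x$ of this line with $\langle m_x,m_x\rangle=\pm1$.
Let $\calE$ be an extension of $\mathbf 1=\E(0)$ by $M(1)$.
In its Hodge realization at $x$, choose lifts $e\in F^0$ and $e'\in\overline F{}^0$ of $1$, and put
\[
r_x(\calE)=\langle e-e',m_x\rangle .
\]
This is independent of the lifts.
Taking $e'=\bar e$, we see that it is real.
For $M=\mathbf 1$ and the Kummer extension of $a\in F^\times$, it is $\pm2\log|a|_x$.

\section{Theta forms and Hilbert-Siegel modular forms}

\subsection{Differential operators in the Fock model}\label{subsec_fock}

Fix a real place, with signature $(p,q)$ and $q\le2$, and write $k=k_u$.
Choose an algebraic orthonormal basis.
The Fock model for $\O(p,q)\times\Sp_{2g}(\R)$ is the ring $P$ of polynomials in $z_{\alpha j}$ and $\zeta_{bj}$, where $\alpha\le p$, $b\le q$ and $j\le g$.
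The variable attached to a coordinate $\xi$ on $U_u^g$ is the operator $\sqrt{\bpi}\,(\xi-\frac1{2\bpi}\partial_\xi)$, and $1\in P$ is the Gaussian.
We call an element of $P$ algebraic if its coefficients are.
The space $\frakp_-\subset\mathfrak{sp}_{2g}(\C)$ of lowering operators is spanned by
\[
L_{ij}=\sum_\alpha\partial_{z_{\alpha i}}\partial_{z_{\alpha j}}-\sum_b\zeta_{bi}\zeta_{bj}.
\]

Write $(y_{\alpha i},t_{bi})$ for the coordinates of $y_i$, and $\omega_{\alpha b}$ for the standard basis of the cotangent space of the symmetric space.
The complex of $\O(p)\times\SO(q)$-invariants in $P\otimes\bigwedge(\omega_{\alpha b})\otimes[k]$ has the differential
\[
D=\sum_{\alpha,b}\omega_{\alpha b}\Bigl(\sum_j(\partial_{z_{\alpha j}}\partial_{\zeta_{bj}}-z_{\alpha j}\zeta_{bj})+\sum_i(t_{bi}\partial_{y_{\alpha i}}+y_{\alpha i}\partial_{t_{bi}})\Bigr).
\]
If $q=1$, we drop the index $b$.
If $q=2$, we put $\zeta_j,\zeta_j'=(\zeta_{1j}\pm\sqrt{-1}\zeta_{2j})/\sqrt2$, define $t_i,t_i'$ in the same way, and put $\omega_\alpha,\omega_\alpha'=(\omega_{\alpha1}\mp\sqrt{-1}\omega_{\alpha2})/\sqrt2$.
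Then $D=D'+D''$, where
\[
D'=\sum_{\alpha,j}\omega_\alpha(\partial_{z_{\alpha j}}\partial_{\zeta_j'}-z_{\alpha j}\zeta_j)+\sum_{\alpha,i}\omega_\alpha'(t_i'\partial_{y_{\alpha i}}+y_{\alpha i}\partial_{t_i}),
\]
and $D''$ is obtained by exchanging primed and unprimed letters.
These are Deligne's operators of total Hodge types $(1,0)$ and $(0,1)$.
On a compact quotient they satisfy the K\"ahler identities and the $D'D''$-lemma \cite{Zuc}.
Types of forms always mean total Hodge types.

Put $A_j=\sum_\alpha z_{\alpha j}\omega_\alpha$, $A_j'=\sum_\alpha z_{\alpha j}\omega_\alpha'$ and $Y_{ij}=\sum_\alpha y_{\alpha i}z_{\alpha j}$.
Let $\Phi_j$ be $1$, $A_j$ or $A_jA_j'$ for $q=0,1,2$, respectively.
Let $W$ be the space of polynomials $Q$ on $n\times g$ matrices which are $\GL_n$-highest weight vectors of weight $k$.
It is irreducible under $\GL_g$.
Its highest weight vector $Q_0$ is a product of leading minors and does not involve the last column.
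The form of \cite{KM,FM} is
\[
\Phi_Q=\Phi_1\cdots\Phi_g\,Q(Y),\qquad Q\in W.
\]
It is closed, and it has type $(g,g)$ if $q=2$.
It is $\U(g)$-equivariant in $Q$ when $W$ is twisted by $\det^{(p+q)/2}$.
If $q=0$, it is killed by $\frakp_-$.
The following lemma is a variant of identities in \cite{KM,FM,BF}.
We need primitives which do not depend on $p$.

\begin{lem}\label{lem_transgression}
Let $q\in\{1,2\}$.
There is a $\U(g)$-equivariant map $\Lambda$ from $\frakp_-\otimes W$ to the complex, defined over $\Qbar$ and compatible with restriction from $p+1$ to $p$, such that
\[
L\Phi_Q=D\Lambda(L\otimes Q)\quad(q=1),\qquad L\Phi_Q=D'D''\Lambda(L\otimes Q)\quad(q=2).
\]
The form $\Lambda_0=\Lambda(L_{gg}\otimes Q_0)$ is $\pm\zeta_g\Phi_1\cdots\Phi_nQ_0(Y)$ if $q=1$, and $-2\Phi_1\cdots\Phi_nQ_0(Y)$ if $q=2$.
\end{lem}

\begin{proof}
First consider one column $(z,\zeta)$ and one isotropic vector $(y,t)$.
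Put $Y=\sum y_\alpha z_\alpha$, $B=\sum y_\alpha\omega_\alpha$ and $B'=\sum y_\alpha\omega'_\alpha$.
If $q=1$, then $\sum y_\alpha^2=t^2$, and
\[
L(AY^m)=2mBY^{m-1}+m(m-1)t^2AY^{m-2}-\zeta^2AY^m=D(\zeta Y^m+mtY^{m-1}).
\]
If $q=2$, then $\sum y_\alpha^2=2tt'$ and $D''Y^m=-\zeta'A'Y^m+mtAY^{m-1}$.
Both $\frac12L(AA'Y^m)$ and $-D'D''Y^m$ are equal to
\[
\sum_\alpha\omega_\alpha\omega_\alpha'Y^m+m(BA'+AB')Y^{m-1}+m(m-1)tt'AA'Y^{m-2}-\zeta\zeta'AA'Y^m .
\]

Any $Q(Y)$ is a sum of terms $(\sum_ic_iY_{ig})^mQ'$, where $Q'$ involves only the first $n$ columns.
The vector $\sum_i c_iy_i$ is isotropic.
The form $\Phi_1\cdots\Phi_nQ'$ is killed by $D$, and by $D'$ and $D''$ if $q=2$.
Hence $L_{gg}\Phi_Q$ has a primitive given by one formula for all $p$.
Project this primitive to the coefficient system $[k]$, using the action of $\GL_n$.

The subspace $L_{gg}\otimes W$ generates $\frakp_-\otimes W$ under $\U(g)$.
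Therefore every $L\Phi_Q$ has a $\U(g)$-finite primitive in the inverse limit of the complexes over $p$, where we remove the twist by $\det^{p/2}$.
Complete reducibility gives an equivariant choice.
The vector $L_{gg}\otimes Q_0$ and its stated primitive are highest weight vectors of the same weight, so we may prescribe this value.
\end{proof}

\subsection{Theta forms and special cycles}\label{subsec_theta}

We regard modular forms of degree $g$ as vector valued functions on $[\Sp_{2g}]$.
Then $\dbar$ is the action of $\bigoplus_u\frakp_{-,u}$.
Let $U$ have type I or II, and let $\phi\in\calS(U(\A_\fin)^g)$.
Let $\theta_U(\phi)$ be the theta series of
\begin{equation}\label{eq_normalization}
c\,\bpi^{-g-\sum_u|k_u|/2}\ \Bigl(\bigotimes_u\Phi_{Q_u}\Bigr)\otimes\phi,
\end{equation}
viewed as a linear function of $\bigotimes_uQ_u$.
The constant $c\in\Qbar^\times$ is fixed in the next theorem.
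This is a closed $E$-valued $2g$-form on $X_U$.
In the symplectic variable it has weight $(k_u,0)+\frac12\dim U$ at $u$.

For totally positive $T\in\Sym_g(F)$, let $Z(T,\phi)$ be the usual weighted special cycle.
Its components are indexed by tuples $(\xi_1,\dots,\xi_g)$ with Gram matrix $2T$, and carry the coefficients $\bigotimes_uQ_u((y_i,\xi_j))\in E$.

\begin{thm}[{\cite{KM,FM}}]\label{thm_KM}
The constant $c$ can be chosen, independently of $\dim U$, with the following property.
For a compact $2g$-cycle $C$ with coefficients in $E^\vee$, the function $\int_C\theta_U(\phi)$ is a holomorphic modular form, and its coefficient at a totally positive $T$ is $C\cdot Z(T,\phi)$.
\end{thm}

The theorem is usually stated with one indefinite place.
It rests on a local statement.
Up to an algebraic constant and the factor $e^{-2\bpi\operatorname{tr}T}$, the form $\bpi^{-(gq+|k|)/2}\Phi_Q(\xi)$ represents the Thom class of the subspace defined by $\xi$, with coefficient $Q((y_i,\xi_j))$.
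For type II, one takes the product of the Thom classes at $v$ and $w$.

Define $\vartheta_U(\phi)$ by replacing $\Phi$ by $\Lambda$ at one indefinite place in \eqref{eq_normalization}, and summing over the indefinite places with the usual signs.
It is a $(0,1)$-form in the symplectic variable.
Lemma \ref{lem_transgression} gives
\begin{equation}\label{eq_dbar}
\dbar\theta_U(\phi)=D'D''\vartheta_U(\phi)\quad\text{(type I)},\qquad
\dbar\theta_U(\phi)=D\vartheta_U(\phi)\quad\text{(type II)}.
\end{equation}

Fix a totally positive definite space $U_0$, whose dimension $2e$ is sufficiently large in terms of $n$.
For $\phi_0\in\calS(U_0(\A_\fin)^g)$, let $G(\phi_0)$ be the average over $[\O(U_0)]$ of the theta series of $\phi_0$ and the Gaussian.
It is a holomorphic form of scalar weight $e$.
Compatibility with restriction gives
\begin{equation}\label{eq_res}
\res\theta_{U\oplus U_0}(\phi\otimes\phi_0)=G(\phi_0)\theta_U(\phi),\qquad
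\res\vartheta_{U\oplus U_0}(\phi\otimes\phi_0)=G(\phi_0)\vartheta_U(\phi).
\end{equation}

\subsection{Fourier coefficients of non-holomorphic forms}\label{subsec_beta}

Let $\calG$ be the space of all $G(\phi_0)$.
Let $\frakH$ be the product of the Siegel upper half spaces, and let $\frakH^*$ be its union with the rational boundary components.
The common zero set of $\calG$ in $\frakH^*$ is closed and stable under $\Sp_{2g}(F)$.
Every orbit has the zero-dimensional cusp in its closure, and the value of $G(\phi_0)$ there is $\phi_0(0)$.
Hence the common zero set is empty.

Since the Satake compactification is compact, some finite dimensional subspace $\calG_0\subset\calG$ has no common zero on $\frakH^*$.
We may assume that it is spanned by forms $G(\phi_0)$ with $\phi_0$ rational valued.
Taking two general members, we fix rational valued $\phi_1,\phi_2$ such that $G_1=G(\phi_1)$ and $G_2=G(\phi_2)$ have no common divisor on $\frakH$.

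Let $\Gamma$ be a principal congruence subgroup which fixes all the data under consideration.
Let $\calM_j$ be the space of holomorphic forms for $\Gamma$ of weight $((\lambda_u,g)+je)_u$.
It has a basis with Fourier coefficients in $\E$ (see \cite[\S10]{Shi}).
Put
\[
\calQ=\calM_2/(G_1\calM_1+G_2\calM_1),
\]
with the induced $\E$-structure.
There are no singular forms in these weights \cite{How81}.
Hence every $\E$-rational linear functional on $\calQ$ is a finite $\E$-linear combination of coordinates of Fourier coefficients at totally positive matrices.

\begin{defn}
A modular $(0,1)$-form $f$ of weight $(\lambda_u,g)_u$ is \emph{admissible} if, for every $G\in\calG$, we have $Gf=\dbar\Psi_G$ for a smooth modular form $\Psi_G$ of moderate growth.
After averaging, we may assume that $\Psi_{G_1}$ and $\Psi_{G_2}$ have level $\Gamma$.
We put
\[
\beta(f)=G_2\Psi_{G_1}-G_1\Psi_{G_2}\in\calQ.
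\]
\end{defn}

By the Koecher principle, $\beta$ is well defined and linear.
It vanishes on $\dbar\Psi$ if $\Psi$ is modular of moderate growth.

\begin{lem}\label{lem_injective}
Let $f$ be an admissible cusp form with $\dbar{}^*f=0$.
If $\beta(f)=0$, then $f=0$.
\end{lem}

\begin{proof}
After changing the $\Psi_{G_i}$ by holomorphic forms, we have $G_2\Psi_{G_1}=G_1\Psi_{G_2}$.
The form $f$ is $\dbar$-closed because $G_1f$ is, so locally $f=\dbar h$.
The functions $h_i=\Psi_{G_i}-G_ih$ are holomorphic, and $G_2h_1=G_1h_2$.
Hence $G_1$ divides $h_1$.
Thus $\Psi=\Psi_{G_1}/G_1$ is smooth and modular, and $\dbar\Psi=f$.

For $G\in\calG_0$, the modular form $G\Psi-\Psi_G$ is holomorphic.
By the Koecher principle, $G\Psi$ has moderate growth.
Since $\calG_0$ has no common zero on $\frakH^*$, so does $\Psi$.
As $f$ decreases rapidly, $\langle f,f\rangle=\langle\Psi,\dbar{}^*f\rangle=0$.
\end{proof}

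\section{Local theta lifts and zeta integrals}

\subsection{Theta lifts at archimedean places}\label{subsec_real}

We keep the notation of \S\ref{subsec_fock}, with $p+q=2g$.
Write $k+j$ for $(k_1+j,\dots,k_n+j)$.
Let $\tau^+$ and $\tau^-$ be the two limits of discrete series of $\Sp_{2g}(\R)$ with Harish-Chandra parameter $(\lambda_1-1,\dots,\lambda_n-n,0)$.
Their lowest $K$-types are $(\lambda,g)$ and $(\lambda,g-2)$, respectively.

The other $K$-types of $\tau^-$ are obtained by adding roots $e_i+e_j$ with $i\le n$, and $-2e_g$.
The $K$-types in $\frakp_-\otimes W$ have the form $(\lambda,g)-e_i-e_j$.
Therefore
\begin{equation}\label{eq_Ktypes}
\dim\Hom_K(W,\tau^+)=\dim\Hom_K(\frakp_-\otimes W,\tau^-)=1,\qquad\Hom_K(W,\tau^-)=0.
\end{equation}

We need four tempered representations with the infinitesimal character of $[k]$.
\[
\begin{array}{c|c|c|c|c|c}
\text{group}&\text{representation}&\text{lowest $K$-type}&\text{degree}&\text{lift}&\text{form}\\ \hline
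\O(2g)&[k]&[k]&0&\tau^+&\Phi_{Q_0}\\
\O(2n+1,1)&\Sigma^+&[k+1,1]\boxtimes\mathbf 1&n+1&\tau^+&\Phi_{Q_0}\\
\O(2n+1,1)&\Sigma^-&[k+1]\boxtimes\sgn&n&\tau^-&\Lambda_0\\
\O(2n,2)&\Sigma^0&[k+2]\boxtimes\mathbf 1&(n,n)&\tau^-&\Lambda_0
\end{array}
\]
Here $\Sigma^0$ is a discrete series representation.
The representations $\Sigma^-$ and $\Sigma^+=\Sigma^-\otimes\det$ are the summands of the representation induced from $\sgn\boxtimes[k+1]$ on $\GL_1(\R)\times\O(2n)$.
They form the $L$-packet with parameter $\delta_u\oplus\sgn\oplus\sgn$.
In each row, the cohomology relative to $\O(p)\times\SO(q)$, with coefficients in $[k]$, has dimension one in the stated degree or type.
It is carried by the lowest $K$-type \cite{VZ}.

\begin{lem}\label{lem_real}
In each row, the theta lift to $\Sp_{2g}(\R)$ is as stated.
The component of the stated form in the lowest $K$-type has nonzero image in the tensor product of the representation and its lift.
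\end{lem}

\begin{proof}
By \cite[Theorem 15]{Pau}, each of the four representations lifts to $\tau^+$ or $\tau^-$.
We check that the lowest $K$-types have minimal degree in the sense of \cite{How}.
The $K$-types of $\Sigma^0$ arise from the lowest one by adding positive noncompact roots, each of which increases the size of the $\O(2n)$-weight.
So their degree is at least $|k|+2n$.
The $\O(2n+1)$-types of $\Sigma^\pm$ contain $[k+1]$ upon restriction to $\O(2n)$.
The action of $-1$ shows that their degree is congruent to $|k|+n+1$ modulo $2$.
So their degree is at least $|k|+n+1$.

These bounds are the degrees of the stated forms.
Each form has a nonzero component in the lowest $K$-type.
Indeed, its value on the highest weight vector of that $K$-type is a product of minors of $(z_{\alpha j})$ in a Witt basis, multiplied by $\zeta_g$ in the third row.
This component is a joint harmonic of minimal degree, so its image is nonzero by \cite{How}.
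Its $\U(g)$-weight is $(\lambda,g)$ or $(\lambda,g-2)$, which identifies the lift.
\end{proof}

\subsection{Computations of zeta integrals}

For a tempered representation $\Sigma$ of a local orthogonal group $H$ in $2g$ variables, put
\[
Z(\phi,\phi',a,a')=\int_H\langle\omega(h)\phi,\phi'\rangle\langle\Sigma(h)a,a'\rangle\,dh.
\]
This converges absolutely, and it is the doubling zeta integral at $s=1/2$.
At a finite place, the doubling integral is a rational function of $q_p^{-s}$.
If the data are algebraic, so are the coefficients of its power series.
Hence $Z$ is algebraic for algebraic data.

\begin{lem}\label{lem_zeta}
Let $\Sigma$ be a representation of $H=\O(p,q)$ in the table.
Let $\phi,\phi'\in P$ be algebraic.
Let $a,a'$ be algebraic vectors in the lowest $K$-type, equipped with an algebraic inner product.
Then $Z(\phi,\phi',a,a')\in\Qbar\,\bpi^{qn}$.
\end{lem}

\begin{proof}
The case $q=0$ is clear.
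Let $d_1,\dots,d_q$ be the Cartan coordinates of $h$, and put $\Delta(h)=\prod_j\cosh d_j$.
We have $\det(1+{}^thh)=4^g\Delta(h)^2$.
A Gaussian integral therefore gives
\[
\langle\omega(h)\phi,\phi'\rangle=R(h)\Delta(h)^{-g-2b},
\]
where $b\in\Z_{\ge0}$ and $R$ is a polynomial over $\Qbar$.
Put $I(s)=\int R(h)\Delta(h)^{-s}\langle\Sigma(h)a,a'\rangle\,dh$.
By dominated convergence, $Z$ is the limit of $I(s)$ as $s$ decreases to $g+2b$.

Let $\Xi_\nu$ be the spherical function with parameter $\nu\in\C^q$.
By \cite[\S9]{Ner},
\[
J(s,\nu):=\int_H\Delta(h)^{-s}\Xi_\nu(h)\,dh
=c_0\,2^{qs}\prod_{j=1}^q\frac{\Gamma(\frac{s-n+\nu_j}2)\Gamma(\frac{s-n-\nu_j}2)}{\Gamma(s-j+1)}.
\]
As $s\to\infty$, the integral is asymptotic to an algebraic multiple of $(\bpi/s)^{pq/2}$.
Stirling's formula then gives $c_0\sim\bpi^{(p-1)q/2}$.

Embed $\Sigma$, over $\Qbar$, in the principal series $\mathcal I_\nu$ induced from $\boxtimes_j\sgn^{\varepsilon_j}|\cdot|^{\nu_j}\boxtimes\xi$, at a point $\nu=\nu^0\in\Z^q$.
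Here $\xi$ is a representation of $\O(p-q)$.
Using the compact picture, we extend $I(s)$ to a function $I(s,\nu)$.
The product of $R$ and a coefficient of $\mathcal I_\nu$ is a coefficient of $\mathcal F\otimes\mathcal I_\nu$, for an algebraic representation $\mathcal F$.
Only the $K$-fixed vectors of $\mathcal F\otimes\mathcal I_\nu$ contribute to the integral.

Filter $\mathcal F$ by the weights $m\in\Z^q$ of the split torus.
The graded pieces of $\mathcal F\otimes\mathcal I_\nu$ are sums of principal series with parameter $\nu+m$.
They have $K$-fixed vectors only if $m\equiv\varepsilon\bmod2$.
For generic $\nu$, the Casimir operator separates the different $m$, and its spectral projections are defined over $\Qbar(\nu)$.
Hence $I(s,\nu)$ is a $\Qbar(\nu)$-linear combination of the $J(s,\nu+m)$.
It follows that $I(s,\nu)/J(s,\nu+\varepsilon)\in\Qbar(s,\nu)$.
For large $s$, this quotient is holomorphic at $\nu^0$.
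We conclude that
\[
I(s)\in\Qbar(s)\cdot J(s,\nu^0+\varepsilon).
\]

At $s=g+2b$, the $j$-th numerator has the arguments $\frac12(2b+1\pm(\nu_j^0+\varepsilon_j))$.
Its leading Laurent coefficient lies in $\Q$ if $\nu^0_j+\varepsilon_j$ is odd, and in $\Q\bpi$ otherwise.
If $q=1$, then $\nu^0=0$ and $\varepsilon=1$, so $Z\in\Qbar\bpi^n$.

Let $q=2$.
The element $-1$ acts on $\Sigma^0$ by $(-1)^{|k|}$.
The infinitesimal character of $\xi$ is obtained from $(k_i+g-i)_{i\le g}$, where $k_g=0$, by deleting $|\nu_1^0|$ and $|\nu_2^0|$.
Hence $\xi(-1)=(-1)^{|k|+2g-3+\nu_1^0+\nu_2^0}$.
Comparing central characters, we see that $\sum_j(\nu_j^0+\varepsilon_j)$ is odd.
So exactly one numerator contributes a factor $\bpi$, and $Z\in\Qbar\bpi^{2n-1}\cdot\bpi$.
\end{proof}

\section{The regulator formula}

\subsection{Choice of global representations}\label{subsec_global}

We recall three facts.
Let $V$ have dimension $2g$ and discriminant character $\chi_V$.
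Consider a parameter $\Pi'\boxplus\chi$ for $\O(V)$, where $\Pi'$ is a quadratic twist of $\Pi$.
Its local components are tempered \cite{Car}.

\begin{enumerate}
\item[(A)] The discrete spectrum with this parameter is multiplicity free and consists of members of the global $L$-packet.
Of a member and its twist by $\det$ at one place, exactly one is automorphic.
This is \cite[Theorem 2.6 and Remark 2.3]{CZ}, as both summands have odd dimension.
These representations are tempered at infinity, hence cuspidal.

\item[(B)] Such a representation $\sigma$ has zero theta lift to $\Sp_{2m}$ for $m\le n$.
Otherwise the unramified correspondence would make $\mathbf 1$ an isobaric summand of $\Pi'\boxplus\chi$.

\item[(C)] The lift of $\sigma$ to $\Sp_{2g}$ is cuspidal, and is nonzero if all the local lifts are nonzero.
It then has the parameter $(\Pi'\boxplus\chi)\chi_V\boxplus\chi_V$.
For large $S$,
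\begin{equation}\label{eq_rallis}
\langle\theta(\phi,a),\theta(\phi',a')\rangle=C_S\,L^S(1,\Pi')L^S(1,\chi)\,Z_S(\phi,\phi',a,a').
\end{equation}
Here $Z_S$ is the zeta integral over $\O(V)(F_S)$, and the class of $C_S$ in $\C^\times/\Qbar^\times$ depends only on $F$, $g$ and $S$.
See \cite[Theorems 1.2 and 1.3]{GQT}.
Both sides are quadratic in the Haar measure on $\O(V)(\A)$, so we may use our measure.
\end{enumerate}

\begin{prop}\label{prop_global}
There are spaces $V'$ of type II and $V^v,V^w$ of type I, of dimension $2g$, with $V^x$ indefinite at $x$ and $V^v(\A_\fin)\cong V^w(\A_\fin)$.
For $\{x,x'\}=\{v,w\}$, there are cuspidal representations
\[
\sigma'^x=\sigma'_\fin\otimes\Sigma_x^-\otimes\Sigma^+_{x'}\otimes\bigotimes_{u\ne v,w}[k_u],\qquad
\sigma^x=\sigma_\fin\otimes\Sigma^0_x\otimes\bigotimes_{u\ne x}[k_u]
\]
of $\O(V')$ and $\O(V^x)$, with parameters $\Pi\kappa\boxplus\chi$ and $\Pi\mu\boxplus\chi$, respectively.
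Their theta lifts to $\Sp_{2g}$ are the same nonzero space
\[
\tau^x\cong\tau_\fin\otimes\tau_x^-\otimes\bigotimes_{u\ne x}\tau^+_u.
\]
The representations $\sigma'_\fin$, $\sigma_\fin$ and $\tau_\fin$ do not depend on $x$.
\end{prop}

\begin{proof}
Choose $V'$ of type II with $\chi_{V'}=\mu$, quasi-split at all finite places.
If $\mu\neq\mathbf 1$, the product formula for Hasse invariants can be arranged at a finite place where $\mu$ is nontrivial.
If $\mu=\mathbf 1$, then $v,w$ are the only real places, and the product formula holds because the two signatures agree.

The parameter $\Pi\kappa\boxplus\chi$ is $\delta_u\oplus\sgn\oplus\sgn$ at $v,w$, and $\delta_u\oplus\sgn\oplus\mathbf 1$ at the other real places.
So the stated archimedean components belong to its packet.
At each finite place, choose a member of the packet with nonzero lift to $\Sp_{2g}$, unramified at almost all places.
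By the conservation relation, this is possible after a twist by $\det$.

At $p_0$, the parameter is a sum of ramified characters.
So no member occurs in the correspondence with $\Sp_{2n}$ \cite{AG}, and hence every member occurs for $\Sp_{2g}$.
By (A), a twist at $p_0$, if necessary, makes $\sigma'^v$ automorphic.
Put $\sigma'^w=\sigma'^v\otimes\det_v\det_w$.
Let $\tau^x$ be the lift of $\sigma'^x$.
By (C) and Lemma \ref{lem_real}, it is nonzero and has the stated components.
Its parameter is $\Pi\chi\boxplus\kappa\boxplus\mu$.

The function $L^S(s,\tau^x,\kappa)=L^S(s,\Pi\mu)L^S(s,\chi)\zeta_F^S(s)$ has a pole at $s=1$.
By \cite[Theorem 7.2.5]{KR}, $\tau^x$ has a nonzero lift $\sigma^x$ to some $\O(V^x)$, with $\dim V^x=2g$ and $\chi_{V^x}=\kappa$.
By the conservation relation, a local representation of $\Sp_{2g}$ occurs for at most one space of dimension $2g$ and given discriminant.
Hence the finite parts of $V^x$ and $\sigma^x$ are determined by $\tau_\fin$, and their real components are given by Lemma \ref{lem_real}.
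The space $V^x$ is anisotropic, and $\sigma^x$ has the parameter $\Pi\mu\boxplus\chi$.
Its lift to $\Sp_{2g}$ is cuspidal, hence irreducible.
It is not orthogonal to $\tau^x$.
Since the parameter of $\tau^x$ is generic, $\tau^x$ has multiplicity one \cite{Art}, and the two spaces coincide.
\end{proof}

Let $X$ be the variety over $F$ with complex fibers $X_{V^u}$.
Put
\[
M=\Hom_{\O(V^v)(\A_\fin)}\bigl(\sigma_\fin,H^{2n}(X,E)\bigr)(n).
\]
Only $\Sigma^0$ and $\Sigma^0\otimes\det$ can contribute to $M_x^{0,0}$, so (A) gives $\dim M_x^{0,0}=1$.
The representation $\sigma_\fin$ is unitary and self-dual, so its copy of type $(n,n)$ is stable under complex conjugation.
Thus $\sigma_\fin$ is defined over $\E$, and $M$ is a polarized motive with coefficients in $\E$.
Fix an inner product on $\sigma_\fin$ over $\E$.
Let $a\mapsto\eta_x(a)$ be a real isometric embedding of $\sigma_\fin$ into the harmonic $(n,n)$-forms on $X_{V^x}$.

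Put $Y=X_{V'}$.
The parameter $\Pi\kappa\boxplus\chi$ does not occur in the boundary cohomology of $Y$, because it has a cuspidal summand of dimension $2n+1$.
By (A), the space
\[
N=\Hom_{\O(V')(\A_\fin)}\bigl(\sigma'_\fin,H^{2n+1}_c(Y,E)\bigr)
\]
has dimension two, with one line from each $\sigma'^x$.
As before, $\sigma'_\fin$ is defined over $\E$, and these lines are spanned by real isometric embeddings $\eta_v',\eta_w'$.
The form $\eta'_x(a)$ has degree $n$ at $x$ and degree $n+1$ at $x'$.
The Hodge star operator satisfies $*\eta_v'=\pm\eta'_w$.

\begin{lem}\label{lem_duality}
Let $b_j=\sum_xB_{xj}\,{*\eta'_x}$, for $j=1,2$, be a $\Qbar$-rational basis of $N$.
Then $\det(B_{xj})\in\Qbar^\times$.
\end{lem}

\begin{proof}
Since $2n+1$ is odd, the cup product defines an alternating form on $N$.
It is defined over $\Qbar$, and its value on $(*\eta_v',*\eta_w')$ is $\pm1$.
Hence its value on $(b_1,b_2)$ is $\pm\det(B_{xj})$.
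\end{proof}

\subsection{Vanishing in low degree}

The next proposition says that our classes become trivial in the larger spaces.
It is in the spirit of \cite{BMM}.
We give a direct proof, which also covers type II.

\begin{prop}\label{prop_vanishing}
Let $(V,\eta)$ be $(V^x,\eta_x(a))$ or $(V',\eta'_x(a))$, and put $U=V\oplus U_0$.
Then $\int_{X_V}\res\alpha\wedge*\eta=0$ for every $\alpha\in H^{\deg\eta}(X_U,E)$.
In type I, we also have $H^{2n+1}(X_U,E)=0$.
\end{prop}

\begin{proof}
Let $(p,q)$ be the signature of $U$ at $x$; recall that $p$ is large.
The space $X_U$ is compact, unless $U$ has type II and Witt index one.
In that case, the terms of Franke's filtration \cite{Fra} beyond the discrete spectrum contribute only in degrees at least $p-1$, half the dimension of the unipotent radical.
So we may assume that $\alpha$ is harmonic and lies in an irreducible discrete representation $\varrho$ of $\O(U)$.

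By \cite{VZ}, cohomology at $x$ in degree less than $p/2$ comes from modules $A_{\mathfrak q}$ whose Levi subgroup has noncompact part $\SO(p-2j,q)$.
In this range, such a module contributes in degree $j$ if $q=1$, and in even degrees at least $2j$ if $q=2$.
This proves the last assertion.
Its Langlands exponent is the half sum of the positive restricted roots of $\SO(p-2j,q)$ \cite[Theorem 6.16]{VZ}.
Let $h_d$ be the element of the split torus with coordinates $d=(d_i)$, and put $|d|=\sum d_i$.
Then some $K$-finite coefficient at $h_d$ is asymptotic to a nonzero multiple of $e^{-j|d|}$ along a regular ray.

Suppose that the integral is nonzero.
Then $\alpha$ has degree $qn$ at $x$, so $j\le n$.
In type II, it has degrees $n$ and $n+1$ at the two places, and the two Langlands exponents differ.
For a residual representation they would both equal the position of the pole.
Hence $\varrho$ is cuspidal.

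The representation $\varrho$ has a nonzero period over $[\O(U_0)]$.
The Fourier coefficient of its theta lift to $\Sp_{4g}$ at the Gram matrix of $V$ unfolds to this period, so that lift is nonzero.
Let $\rho$ be the first nonzero lift of $\varrho$.
It is a cuspidal representation of $\Sp_{2m}$, with $m\le2g$.
Since $p$ is large, we are in Weil's convergent range.
The lift of $\rho$ to $\O(U)$ is square integrable and not orthogonal to $\varrho$.
Its matrix coefficients are sums of products of the local integrals
\[
\int_{\Sp_{2m}}\langle\omega(\gamma,h)\phi,\phi'\rangle\,\overline{\langle\rho(\gamma)f,f'\rangle}\,d\gamma
\]
by the Rallis inner product formula \cite{Li}.

We estimate this integral at $x$ for $h=h_d$.
Write $U_x=\R^{q,q}\oplus\R^{p-q}$, and factor $\phi$ and $\phi'$ accordingly.
On the first factor, $h_d$ dilates $m$ coordinates by $e^{d_i}$ and $m$ coordinates by $e^{-d_i}$, for each $i$.
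So the first coefficient is at most $e^{-m|d|}$ times Schwartz seminorms of fixed order.
It is therefore $O(e^{-m|d|}\|\gamma\|^{B})$, with $B$ depending only on $n$.
The second coefficient is $O(\|\gamma\|^{-(p-q)/2})$.
Since $p$ is large, the integral is $O(e^{-m|d|})$.
Hence $m\le j\le n$.

The same argument applies to every discrete representation which pairs nontrivially with $\eta$.
Thus the pairing vanishes on the orthogonal complement of the lifts of cusp forms on $\Sp_{2m}$, $m\le n$.
We may therefore assume that $\alpha$ is such a lift.
By the seesaw identity for $\O(V)\times\O(U_0)\subset\O(U)$, the form $\eta$ has a nonzero lift to $\Sp_{2m}$.
This contradicts (B).
\end{proof}

\subsection{Arithmeticity of the lifts from \texorpdfstring{$Y$}{Y}}

For $\phi'\in\calS(V'(\A_\fin)^g)$ and $a'\in\sigma'_\fin$, put
\[
f'_x(\phi',a')=\int_Y\vartheta_{V'}(\phi')\wedge*\eta_x'(a').
\]
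For reasons of degree, only the term with $\Lambda$ at $x$ contributes.
So $f_x'$ is a $(0,1)$-form in the direction of $x$, with components in $\tau^x$.

\begin{prop}\label{prop_betti}
The forms $f_x'(\phi',a')$ are admissible.
If $\phi'$ and $a'$ are algebraic, then $\sum_xB_{xj}\,\beta(f'_x(\phi',a'))$ is $\Qbar$-rational for $j=1,2$.
\end{prop}

\begin{proof}
By linearity, we may assume that $\phi'$ and $a'$ are algebraic.
Let $C$ be a compact $(2n+1)$-cycle with algebraic coefficients which is Poincar\'e dual to $b_j(a')$.
Cohomology with compact support is also computed by rapidly decreasing forms \cite{Bor}.
Hence the harmonic form $b_j(a')$ differs from $C$ by the boundary of a rapidly decreasing current.
By \eqref{eq_dbar}, $\sum_xB_{xj}f_x'$ differs from $f_C=\int_C\vartheta_{V'}(\phi')$ by $\dbar$ of a modular form of moderate growth.
It suffices to treat $f_C$.

Let $\iota$ denote the map on chains dual to $\res$.
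By Proposition \ref{prop_vanishing}, we have $\iota C=\partial C'$ for a compact chain $C'$ on $X_{V'\oplus U_0}$ with algebraic coefficients.
By \eqref{eq_dbar}, \eqref{eq_res} and Stokes' theorem,
\[
\dbar\int_{C'}\theta(\phi'\otimes\phi_0)=\int_{\iota C}\vartheta(\phi'\otimes\phi_0)=G(\phi_0)f_C .
\]
So $f_C$ is admissible.

Take two copies $U_1,U_2$ of $U_0$, and such chains $C_i$ on $X_{V'\oplus U_i}$.
Then $\iota C_1-\iota C_2$ is a cycle on $X_{V'\oplus U_1\oplus U_2}$.
By \eqref{eq_res}, $\beta(f_C)$ is represented by
\[
\int_{\iota C_1-\iota C_2}\theta(\phi'\otimes\phi_1\otimes\phi_2).
\]
By Theorem \ref{thm_KM}, its coefficients at totally positive matrices are algebraic.
\end{proof}

\subsection{Extensions and their regulators}\label{subsec_ext}

Let $\phi\in\calS(V^v(\A_\fin)^g)$ and $a\in\sigma_\fin$ be $\E$-rational.
Put
\[
f_x=\int_{X_{V^x}}\vartheta_{V^x}(\phi)\wedge\eta_x(a).
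\]
This is again a $(0,1)$-form in the direction of $x$, with components in $\tau^x$.

Let $X_1,X_2,X_{12}$ be the varieties over $F$ attached to $V^v\oplus U_1$, $V^v\oplus U_2$ and $V^v\oplus U_1\oplus U_2$.
The maps $\res$ form a commutative square.
Let $\mathbb H$ be the cohomology in degree $2g$ of the total complex of
\[
R\Gamma(X_{12},E)\longrightarrow R\Gamma(X_1,E)\oplus R\Gamma(X_2,E)\longrightarrow R\Gamma(X,E).
\]
We have $H^{2g-1}(X_i,E)=0$, and the second differential of the spectral sequence vanishes for reasons of weight.
Omitting $E$ from the notation, we obtain an exact sequence over $F$,
\begin{equation}\label{eq_sequence}
0\to\frac{H^{2n}(X)}{\sum_i\res H^{2n}(X_i)}\to\mathbb H\to\ker\Bigl(H^{2g}(X_{12})\to\bigoplus_iH^{2g}(X_i)\Bigr)\to0.
\end{equation}
The vector $a$ defines a projection $H^{2n}(X)\to M(-n)$.
The groups $H^{2n}(X_i)$ have type $(n,n)$ by \cite{VZ}.
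Hence Proposition \ref{prop_vanishing} shows that the projection factors through the left hand term.

Let $\ell$ be an $\E$-rational functional on $\calQ$.
Write it as a combination of coefficients at totally positive matrices, and put
\[
z_\ell=\ell\bigl([\theta(\phi\otimes\phi_1\otimes\phi_2)]\bigr)\in H^{2g}(X_{12}).
\]
By Theorem \ref{thm_KM}, this is the class of a combination of special cycles, which is the same at all real places.
So it defines a morphism $\E(-g)\to H^{2g}(X_{12})$ over $F$.
By \eqref{eq_res}, its image on $X_1$ is $\ell(G_2[\theta(\phi\otimes\phi_1)])=0$, and likewise on $X_2$.
Pull back \eqref{eq_sequence} along $z_\ell$, push it out to $M(-n)$, and twist by $\E(g)$.
We obtain an extension of geometric origin
\[
0\to M(1)\to\calE_\ell\to\mathbf 1\to0 .
\]

\begin{prop}\label{prop_regulator}
The form $f_x$ is admissible, and $r_x(\calE_\ell)=c_1\bpi\,\ell(\beta(f_x))$.
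Here $c_1\in\Qbar^\times$ does not depend on $\ell$.
\end{prop}

\begin{proof}
We work on the complex fibers at $x$ and write $\eta=\eta_x(a)$.
On $X_i$, an $(n,n)$-form killed by $D'D''$ is a sum of a harmonic form, a $D'$-exact form and a $D''$-exact form.
The functional $y\mapsto\int_X\res y\wedge\eta$ kills the last two, since $\eta$ is harmonic.
It kills the first by Proposition \ref{prop_vanishing}, since $*\eta=\pm\eta$.
By Hodge theory, there is a current $\xi_i$ on $X_i$ such that
\[
\xi_i(D'D''y)=\int_X\res y\wedge\eta
\]
for all $(n,n)$-forms $y$.
By \eqref{eq_dbar} and \eqref{eq_res}, we have $\dbar\,\xi_i(\theta(\phi\otimes\phi_0))=G(\phi_0)f_x$ for any $\phi_0$, at a sufficiently small level.
So $f_x$ is admissible.

Put $\xi=\xi_1\circ\res-\xi_2\circ\res$.
This current on $X_{12}$ kills the $D'D''$-exact forms.
By the $D'D''$-lemma, it defines a functional on $H^{g,g}(X_{12})$.
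By \eqref{eq_res}, $\beta(f_x)$ is represented by $\xi(\theta(\phi\otimes\phi_1\otimes\phi_2))$.
Hence $\ell(\beta(f_x))=\xi(z_\ell)$.

Represent $z_\ell$ by a closed $(g,g)$-form $z$.
On $X_i$, write $\res z=D'D''y_i$.
The form $y=\res y_1-\res y_2$ on $X$ is killed by $D'D''$.
So $y=h+D'y'+D''y''$ with $h$ harmonic, and
\[
\xi(z_\ell)=\int_Xy\wedge\eta=\int_Xh\wedge\eta.
\]
The differential of the total complex is
\[
(\alpha,\alpha_1,\alpha_2,\alpha_0)\mapsto(D\alpha,\ \res\alpha-D\alpha_1,\ \res\alpha-D\alpha_2,\ \res\alpha_1-\res\alpha_2+D\alpha_0).
\]
The elements
\[
e=(z,-D'y_1,-D'y_2,-D'y''),\qquad e'=(z,D''y_1,D''y_2,D''y')
\]
are cocycles lifting $z$, and they lie in $F^g$ and $\overline F{}^g$, respectively.
Adding the coboundary of $(0,y_1,y_2,0)$ to $e'-e$ gives $(0,0,0,h+D(y'+y''))$.
So $e'-e$ represents the class of $h$.
The Tate twists contribute the factor $(2\bpi\sqrt{-1})^{g-n}=2\bpi\sqrt{-1}$, and the assertion follows.
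\end{proof}

\subsection{Proof of the regulator formula}

\begin{thm}\label{thm_main}
There are extensions $\calE_1,\calE_2$ as in \S\ref{subsec_ext} such that
\[
\det\bigl(r_x(\calE_j)\bigr)\sim\bpi^2\,\frac{L(1,\pi,\mu)}{L(1,\pi,\kappa)}\sim\frac{L''(0,\pi,\mu)}{L(0,\pi,\kappa)}.
\]
\end{thm}

\begin{proof}
By Howe duality, the global lifts factor through surjections
\[
\calS(V^v(\A_\fin)^g)\otimes\sigma_\fin\to\tau_\fin,\qquad\calS(V'(\A_\fin)^g)\otimes\sigma'_\fin\to\tau_\fin,
\]
which are unique up to scalars.
In particular, their kernels are independent of $x$ and are defined over $\Qbar$.
They give two $\Qbar$-structures on $\tau_\fin$, which are proportional by Schur's lemma.
Choose $\E$-rational $\phi$ and $a$ such that $\phi\otimes a$ has nonzero image.
Choose an algebraic tensor $\sum_i\phi_i'\otimes a_i'$ whose image spans the same line.
Put $f'_x=\sum_if'_x(\phi_i',a_i')$.

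By Lemma \ref{lem_real}, $f_x$ and $f_x'$ are nonzero.
Both have components in $\tau^x$, so \eqref{eq_Ktypes} gives
\[
f_x=c_xf_x',\qquad c_x\in\C^\times.
\]
We compute their norms by \eqref{eq_rallis}.
The power of $\bpi$ in \eqref{eq_normalization} is the same for the two types.
The finite and the definite places contribute algebraic numbers.
By Lemma \ref{lem_zeta}, the indefinite places contribute $\bpi^{2n}$ for $f_x$, and $\bpi^n\cdot\bpi^n$ for $f'_x$.
The factor $C_SL^S(1,\chi)$ cancels, and the Euler factors in $S$ are nonzero algebraic numbers at $s=1$.
Hence
\begin{equation}\label{eq_c}
|c_x|^2\sim L(1,\pi,\mu)/L(1,\pi,\kappa).
\end{equation}

By \eqref{eq_Ktypes}, $\tau^x$ contains no form of weight $(\lambda_u,g)_u$, so $\dbar{}^*f_x=0$.
By Lemma \ref{lem_injective}, $\beta(f_v)$ and $\beta(f_w)$ are linearly independent.
Choose $\E$-rational functionals $\ell_1,\ell_2$ on $\calQ$ with $\det(\ell_j\beta(f_x))\neq0$, and put $\calE_j=\calE_{\ell_j}$.

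By Proposition \ref{prop_betti}, the product of the matrices $(\ell_i\beta(f'_x))$ and $(B_{xj})$ has algebraic entries.
By Lemma \ref{lem_duality}, $\det(\ell_j\beta(f_x'))\in\Qbar^\times$.
Proposition \ref{prop_regulator} now gives
\[
\det\bigl(r_x(\calE_j)\bigr)\sim\bpi^2c_vc_w.
\]
The left hand side is real.
Taking absolute values and using \eqref{eq_c}, we obtain the first relation.

By \eqref{eq_gamma}, the quotient of the archimedean factors for $\mu$ and $\kappa$ is $(\Gamma_\R(s)/\Gamma_\R(s+1))^2$.
It equals $\bpi^2$ at $s=1$, and its leading term at $s=0$ is $4s^{-2}$.
The root numbers are signs.
So the functional equations give the second relation.
\end{proof}

\begin{cor}\label{cor_main}
With $\varphi$ as in Theorem \ref{thm_intro}, we have
\[
L''(0,\pi,\mu)\sim\bpi^{\sum_u\sum_i\lambda_{u,i}}\langle\varphi,\varphi\rangle\det\bigl(r_x(\calE_j)\bigr).
\]
\end{cor}

\begin{proof}
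Put $d=[F:\Q]\ge2$.
By \cite[Corollary 5.13]{HK} (see also \cite{Liu}), the critical value $L(1,\pi,\kappa)$ is an algebraic multiple of $\bpi^{\sum\lambda_{u,i}+d(n+1)}\langle\varphi,\varphi\rangle$.
It is nonzero.
The functional equation gives $L(0,\pi,\kappa)\sim\bpi^{-d(n+1)}L(1,\pi,\kappa)$.
\end{proof}

It remains to identify $M$.
This was not used above.

\begin{prop}\label{prop_motive}
The motive $M$ has rank $2n+1$, and $L^S(s,M)=L^S(s,\pi,\mu)$ for large $S$.
\end{prop}

\begin{proof}
We work at $v$.
The $L$-packet of $\Sigma^0$ consists of $\Sigma^0$, representations $\Sigma_1,\dots,\Sigma_n$, and their twists by $\det$.
We normalize $\Sigma_i$ so that its lowest $\O(2n)$-type has fewer than $n$ rows.
Then $\Sigma^0$ and the $\Sigma_i$ occur in the correspondence with $\Sp_{2n}(\R)$ \cite{Pau}, and their twists do not.
Relative to $\O(2n)\times\SO(2)$, the representation $\Sigma_i\otimes\det$ has cohomology of dimension two, and $\Sigma_i$ has none.
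Indeed, the relevant highest weight vector contains the top exterior power of an orthogonal block of $\C^{2n}$ \cite{VZ}.

Let $\chi'$ be the composite of $\chi$ with the spinor norm.
The lowest $K$-types show that the twist by $\chi'_v$ fixes $\Sigma_i$ and sends $\Sigma^0$ to $\Sigma^0\otimes\det$.

An automorphic representation with parameter $\Pi\kappa\boxplus\mathbf 1$ has an $L$-function with a pole at $s=1$.
By \cite{GJS}, its twist by $\det$ at some even set of places lifts to $\Sp_{2n}$.
Hence the number of its local components which do not lift to $\Sp_{2n}$ is even.
Apply this to $\sigma^v\otimes\chi'$.
Replacing $\Sigma^0$ by $\Sigma_i$ in $\sigma^v$ would change that number by one.
By (A), it is therefore $\Sigma_i\otimes\det$ which occurs with $\sigma_\fin$.
So $M$ has rank $2n+1$, and the motive $M^\dagger$ attached to $\sigma_\fin\otimes\det_{p_0}$ has rank one.

The representation $\sigma^v\otimes\det_v\det_{p_0}\otimes\chi'$ has the component $\Sigma^0$ at $v$.
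After a twist by $\det$ at an even set of finite places, it is the lift of a holomorphic form of degree $n$.
By \cite{FM}, it pairs nontrivially with special cycles of codimension $n$, which are defined over $F$.
The reciprocity law for connected components shows that the twist by $\chi'$ multiplies the Galois action by $\chi$, and that the twists by $\det$ do not change it.
Hence the Galois group acts on $M^\dagger$ by $\chi$.

Finally, we apply the stable trace formula of \cite{KSZ} to the compact Shimura variety for $\SO(V^v)$, and combine it with \cite{Art} as in \cite[\S10]{Kot}.
The test function is cuspidal at two real places, so the elliptic and discrete parts agree.
The proper elliptic endoscopic groups are products of two even orthogonal groups.
They do not contribute to $\Pi\mu\boxplus\chi$, whose summands have odd dimension.
The remaining term is a multiple of the trace of the Satake parameter in the standard representation.
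Comparing ranks, we obtain $L^S(s,M\oplus M^\dagger)=L^S(s,\Pi\mu)L^S(s,\chi)$.
\end{proof}

This completes the proof of Theorem \ref{thm_intro}.

\begin{proof}[Proof of Corollary \ref{cor_intro}]
The curve $A$ is modular \cite{FLS}, and its $2n$-th symmetric power $\Pi$ is cuspidal \cite{NT}.
The representation $\Pi$ is self-dual with trivial central character.
By \cite{Art}, it is the transfer of a holomorphic cuspidal representation $\pi$ of weight $n+1$.
We have $L(s,\pi,\mu)=L(s+n,\Sym^{2n}A\otimes\mu)$.
\end{proof}

We end with the relation to the full conjecture.

\begin{rem}\label{rem_final}
The real Deligne cohomology of $M(1)$ is the sum of the real lines in $M_v^{0,0}$ and $M_w^{0,0}$.
Modulo $\Qbar^\times$, Beilinson's rational structure on its determinant differs from $m_v\wedge m_w$ by Deligne's period of the critical motive $M\otimes\chi$.
Thus Theorem \ref{thm_main} says that Beilinson's formula for $\calE_1\wedge\calE_2$ is equivalent to Deligne's conjecture for $L(0,\pi,\kappa)$, both modulo $\Qbar^\times$.

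Beilinson's conjecture also asks that the classes come from integral $K$-theory and span it.
We do not prove this.
The restriction to two places is used in Lemma \ref{lem_duality}.
With $r>2$ places, the relevant degree of $Y$ is $rn+1$, which is not the middle degree.
\end{rem}

\end{document}
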